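\documentclass{conm-p-l}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathfrak M}
\newcommand{\Li}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{On Fourier's Law in a Random Matrix Model of Quantum Heat Conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random matrix, Green--Kubo formula, heat equation}

\begin{abstract}
Lebowitz, Lytova and Pastur studied a small system coupled to an $n$-level reservoir by a random matrix, and obtained irreversible dynamics in the van Hove limit. We consider an isolated lattice of $n$-level systems, in any dimension, whose neighbours are coupled by time independent random matrices. For a class of densities of states we prove that, in the limit $n\to\infty$ and at infinite temperature, energy transport is diffusive at every \emph{fixed} small coupling $v$. The Green--Kubo integral stays between two positive constants for all large times and all volumes. The energy correlations follow the heat equation up to an error $O(\sqrt v)$, uniformly in time, wave number and volume. No noise is added and no van Hove limit is taken.
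\end{abstract}

\maketitle

\section{Introduction}

Lebowitz and Pastur \cite{LP} proposed to describe the coupling of a quantum system to a reservoir by a Gaussian random matrix. Lebowitz, Lytova and Pastur \cite{LLP} found the reduced dynamics of this model for a large reservoir and showed that it becomes Markovian in the van Hove limit. The purpose of such models is to obtain irreversible laws from Hamiltonian dynamics. For extended systems the basic law of this kind is Fourier's, whose derivation is the challenge posed in \cite{BLR}. The van Hove limit cannot decide it, because the conductivity is an integral over all times at a fixed coupling. Here we couple many reservoirs to each other and prove that the resulting isolated system conducts heat normally at fixed coupling.

We now define the model. Let $\rho$ be a probability density on $\mathbb R$ with mean zero and variance $\chi$. We assume that $\log\rho$ is analytic, with bounded derivative, in a strip around $\mathbb R$, and that
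\begin{equation}\label{rho}
c\langle E\rangle^{-p}\le\rho(E)\le C\langle E\rangle^{-p},\qquad p>5,
\end{equation}
where $\langle E\rangle=(1+E^2)^{1/2}$. An example is $\rho(E)=c(1+E^2)^{-3}$. The $N$-fold convolution of $\rho$ is denoted by $\rho_N$. Let $g$ be real and even on $\mathbb R$, analytic and rapidly decaying in a strip, and normalized by $2\pi g(0)^2=1$. Put
\begin{equation}\label{sigma}
\sigma(S',S)=g(S'-S)\,\bigl(\rho_2(S')\rho_2(S)\bigr)^{-1/4}.
\end{equation}
This is the form that the eigenstate thermalization ansatz \cite{Sr} gives to matrix elements between states of energies $S'$ and $S$.

Each site $x$ of the torus $(\mathbb Z/L\mathbb Z)^d$, $d\ge1$, $L\ge5$, carries a copy of $\mathbb C^n$ and a diagonal Hamiltonian $h_x$. Its eigenvalues $E_1,\dots,E_n$ are the quantiles of orders $(j-\frac12)/n$ of $\rho$ conditioned on $[-\log n,\log n]$. Each nearest neighbour bond $b=\{x,y\}$ carries a Hermitian matrix $V_b$ on $\mathbb C^n\otimes\mathbb C^n$. These matrices are independent, centered and complex Gaussian, with
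\[
\mathbf E\,(V_b)_{ij,kl}\overline{(V_b)_{i'j',k'l'}}
=n^{-2}\sigma^2(E_i+E_j,E_k+E_l)\,\delta_{ii'}\delta_{jj'}\delta_{kk'}\delta_{ll'}.
\]
The Hamiltonian, the local energies and the currents are
\begin{equation}\label{H}
H=\sum_xh_x+v\sum_bV_b,\qquad e_x=h_x+\frac v2\sum_{b\ni x}V_b,\qquad j_{xy}=i[e_x,e_y].
\end{equation}
With $U(t)=e^{itH}$ and $Q(t)=U(t)QU(-t)$ we have $\dot e_x=-\sum_yj_{xy}$, where only $|x-y|\le2$ contribute. For $k\in(2\pi\mathbb Z/L)^d$ put
\[
\hat e_k=L^{-d/2}\sum_xe^{ikx}e_x,\qquad J=L^{-d/2}\sum_x\sum_{y:\,y_1>0}y_1\,j_{x,x+y}.
\]
Let $\tr$ be the normalized trace, which is the state of infinite temperature. We study
\begin{equation}\label{corr}
C_L(k,t)=\lim_{n\to\infty}\mathbf E\tr \hat e_k^{\,*}\,\hat e_k(t),\qquad
\Phi_L(t)=\lim_{n\to\infty}\mathbf E\tr J\,J(t),
\end{equation}
and the Green--Kubo integral
\[
\kappa_L(t)=\int_0^t(1-s/t)\,\Phi_L(s)\,ds .
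\]
The limits exist and the traces are selfaveraging (Theorem \ref{t:lim}). Our main result is Theorem \ref{t:main}. Put $D=v^2/2$ and $\lambda(k)=2\sum_i(1-\cos k_i)$. The theorem shows that there are $v_0>0$ and $C$ such that for $0<v\le v_0$, \emph{all} $L$, \emph{all} $k$ and \emph{all} $t\ge1$,
\[
|\kappa_L(t)-\chi D|\le CD(\sqrt v+1/t),\qquad
|C_L(k,t)-\chi e^{-D\lambda(k)t}|\le C\sqrt v .
\]
In particular the conductivity neither diverges nor vanishes.

Chains with random matrix couplings were proposed as models of Fourier's law by Michel, Mahler and Gemmer \cite{MMG}. Chalker and Hahn \cite{CH} derived a classical master equation for such a chain at large $n$ and weak coupling. Pollock, Kroth, Riddell and Iadecola \cite{PKRI} studied a related $n=\infty$ chain numerically, and named a proof of energy diffusion as the ultimate goal. Diffusion in chains of SYK dots was derived, by physical arguments, in \cite{GQS}. The rigorous results known to us take a weak coupling limit \cite{DL}, add noise \cite{BHLLO}, treat non-Hamiltonian dynamics \cite{BK} or a single particle in a bath \cite{DF}, or bound the diffusion constant from one side \cite{Pr}. We know of no earlier proof of two-sided diffusive bounds for the energy of an isolated, interacting quantum lattice system at fixed coupling.

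The proof adapts several known ideas. Writing an observable as the difference of a forward and a backward martingale is a device from the theory of Markov processes \cite{KV,LZ}. Telescoping microcanonical averages belongs to Varadhan's non-gradient method \cite{Va}. Complex translations of the energy were used for quantum relaxation in \cite{JP}. The operator $\partial_b$ below is Voiculescu's difference quotient \cite{Vo}. The new points are exact analogues of martingales for the Hamiltonian flow (Section \ref{s:time}), and a convergent expansion which represents the relevant observables through them (Section \ref{s:eq}).

Constants $C,c,C_m$ never depend on $L$, $v$, $k$ or time, and $v$ is always assumed small enough.

\section{Selfaveraging and the Limit $n\to\infty$}\label{s:lim}

The limit is described by a Fock space, which combines the constructions of \cite{Sh} and \cite{CC}. A \emph{word} is a finite sequence of bonds, considered up to transpositions of adjacent disjoint bonds. If $m$ letters of a word contain the site $x$, they cut $x$ into $m+1$ \emph{faces}, ordered from left to right. Each face carries a real variable, its energy. Let $\F$ be the direct sum, over all words, of the spaces $L^2$ of the face energies. Let $\Omega=\prod_x\sqrt{\rho(E_x)}$ on the empty word.

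The operator $h_x$ multiplies by the energy of the leftmost face of $x$. For $b=\{x,y\}$, the operator $\ell_b$ adds the letter $b$ on the left and multiplies by
\[
a(E',E)=\sigma(S',S)\sqrt{\rho(E_x')\rho(E_y')},\qquad S'=E'_x+E'_y,\quad S=E_x+E_y .
\]
Here $E'$ are the two new faces and $E$ the two former leftmost faces. By \eqref{rho}, $\rho_2$ is comparable to $\rho$, so for every $j\ge0$
\begin{equation}\label{a}
\sup_E\int|S'-S|^j\,a(E',E)^2\,dE'<\infty .
\end{equation}
Thus $V_b=\ell_b+\ell_b^*$ is bounded. We define $H$, $e_x$, $j_{xy}$ by \eqref{H}. The mirror images of $h_x,\ell_b,V_b,H$, acting on the right end of a word, are denoted by $h_x^r,r_b,V_b^r,H^r$. We put $\tau(Q)=\langle\Omega,Q\Omega\rangle$.

\begin{theorem}\label{t:lim}
For fixed $L$ and $t$ the limits \eqref{corr} exist and equal $\tau(\hat e_k^{\,*}\hat e_k(t))$ and $\tau(JJ(t))$. The variances of the traces in \eqref{corr} tend to zero.
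\end{theorem}

\begin{proof}
Expand $U(\pm t)$ in Dyson series in $v$. By \eqref{a}, $\|\mathbf EV_b^2\|\le C$, so $\mathbf E\tr V_b^{2m}\le(2m-1)!!\,C^m$ by the noncommutative Khintchine inequality \cite{Bu}. Also $\tr h_x^4\le C$. By H\"older's inequality the series converge uniformly in $n$, and the two explicit factors $h_x$ may be truncated. So it suffices to treat products of $V_b$'s and bounded Lipschitz functions of the $h_x$.

Wick's formula gives a sum over pairings of equal letters. If $m_x$ pairs contain $x$, this site contributes a factor $n^{-m_x-1}$ and at most $m_x+1$ free indices, with equality exactly when these pairs do not cross. Since $|E_j|\le\log n$, a pairing with a crossing at some site contributes $O(n^{-1}\log^Cn)$. The other pairings give Riemann sums for integrals with a factor $\rho$ for each free index and a factor $\sigma^2$ for each pair. These integrals converge absolutely by \eqref{a}. Matching each $\ell_b^*$ with the $\ell_b$ that it annihilates gives the same integrals for $\tau$.

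Finally, each matrix entry has variance at most $n^{-2}\log^Cn$, and by Duhamel's formula the gradients of the traces have second moments $O(\log^Cn)$. The Poincar\'e--Nash inequality, used as in \cite{LLP}, gives the last assertion.
\end{proof}

Let $\M$ be the von Neumann algebra generated by the $V_b$ and the bounded functions of the $h_x$. The state $\tau$ is a limit of traces, hence a trace. The vector $\Omega$ is cyclic, since $a\ne0$ almost everywhere. Left and right operators commute, because $[\ell_b^*,r_b]=[r_b^*,\ell_b]$ is the symmetric operator $\eta_b$ described below, and all other commutators vanish. So $\F=L^2(\M,\tau)$, and the right operators are right multiplications. We identify $Q$ with $Q\Omega$. Then $Q(t)=e^{it\Li}Q$ with $\Li=H-H^r$.

For a set of sites $\Lambda$ let $S_\Lambda=\sum_{x\in\Lambda}h_x$. Let $H_\Lambda$ be the sum of the terms of $H$ contained in $\Lambda$, and $H^\Lambda$ the sum of the terms not meeting $\Lambda$. Put $U^0_\Lambda(t)=e^{it(H^\Lambda+S_\Lambda)}$. Let $P_\Lambda$ be the projection on the vectors with no letter meeting $\Lambda$ and with a factor $\sqrt{\rho(E_x)}$ for each $x\in\Lambda$. This is the partial trace over $\Lambda$, that is, the conditional expectation onto the algebra $\M^\Lambda$ generated outside $\Lambda$.

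We also need a \emph{marked} copy of the letter $b$, created by operators $\ell_b',r_b'$ with the same kernel $a$. Let $\F_b'$ be the space of words with exactly one marked letter, equal to $b$. The operators $H,H^r,\Li$ act on it as before. The operator $\eta_b=\ell_b'^*r_b'=r_b'^*\ell_b'$ on $\F$ vanishes on words meeting $b$. On other words it acts on the two faces of $b$ with the kernel
\begin{equation}\label{eta}
\sqrt{\rho(E'_x)\rho(E'_y)}\;\sigma^2(S',S)\sqrt{\rho(E_x)\rho(E_y)} .
\end{equation}
For $Q\in\M$ the operator $\ell_b'^*Q\ell_b'$ commutes with the right operators. It is therefore an element $\eta_b(Q)$ of $\M$, and its vector is $\eta_bQ$. The map $\eta_b$ is completely positive and symmetric with respect to $\tau$, hence bounded on all $L^q(\M)$. It commutes with multiplication by $\M^b$.

All decay in time will come from complex shifts. Fix $\gamma>0$ so small that the assumptions on $\rho$ and $g$ hold for $|\Im E|\le10\gamma$, and that $\log\rho_2$ is analytic there with bounded derivative. Let $\Sigma^x_\theta$ add $\theta$ to the energies of all faces of $x$. On $\F_b'$, for $x\in b$, the \emph{left shift} adds $\theta$ only to the faces of $x$ to the left of the marked letter. The \emph{right shift} is its mirror image. All these are unitary for real $\theta$. We write $Q^\theta$ for the conjugate of $Q$ by a shift, and put
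\[
\|\psi\|_{(x)}=\|\Sigma^x_{i\gamma}\psi\|+\|\Sigma^x_{-i\gamma}\psi\|\ \ge\ \|\psi\|.
\]

\begin{lemma}\label{l:shift}
Let $\theta$ be imaginary, $|\theta|\le3\gamma$. For $\Sigma_\theta^x$ and for the left shift,
\begin{equation}\label{shift}
\|H^\theta-H-\theta\|\le Cv|\theta|,\qquad \|e^{itH^\theta}\|\le e^{-t\Im\theta+Cv|\theta t|}.
\end{equation}
The same holds if some bonds are deleted from $H$. If $N$ sites are shifted, $\theta$ is replaced by $N\theta$ in the bounds. The left shift commutes with $H^r$, and the mirror statements hold for the right shift. The operators $V_b,\ell_b',r_b',\eta_b$, and the iterated commutators of $V_b$ and $\ell_b'$ with $H$, stay bounded when the arguments of their kernels are shifted in this way.
\end{lemma}

\begin{proof}
A shift adds $\theta$ to $h_x$ and changes the arguments of $a$ in the at most $2d$ bonds containing $x$. The bound \eqref{a} holds for the shifted kernels, so Cauchy's formula gives $\|V_b^\theta-V_b\|\le C|\theta|$. Duhamel's formula then gives the bound on the group. The right operators involve only rightmost faces, which the left shift does not move. A commutator of $\ell_b$ or $\ell_b'$ with $\sum h_x$ multiplies the kernel by $S'-S$, and commutators with the $V$'s involve only neighbouring bonds. So the last assertion follows from \eqref{a}.
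\end{proof}

\section{Locality}

We say that a vector $\psi$ of $\F$ or $\F_b'$ has \emph{size} $R$ if it is supported in the ball of radius $R$ around the origin (outside the ball there are no letters, and the faces carry $\sqrt\rho$), its words have at most $R$ letters, and
\begin{equation}\label{size}
\sum_w\sup_{|y_f|\le\gamma}\|\psi_w(\cdot+iy)\|^2\le e^{2R}.
\end{equation}
Here the faces $f$ in the ball are shifted independently. A vector is \emph{tame} if, for all $m$ and $R\ge1$, its distance to the vectors of size $R$ is at most $C_mR^{-m}$. It is \emph{strongly tame} if this distance is at most $Ce^{-R^c}$. For a family $(\psi_b)$ indexed by bonds we use the norm $\sum_b\|\psi_b\|$, and size $R$ includes that $\psi_b=0$ for $b$ outside the ball. Tameness always refers to constants uniform in $L$ and $v$. Replacing $R$ by $R^C$ in these definitions changes nothing.

By Lemma \ref{l:shift}, applied to the left and right shifts, vectors $\xi,\zeta\in\F_b'$ of size $R$ satisfy
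\begin{equation}\label{decay}
|\langle\zeta,e^{it\Li}\xi\rangle|+\|\ell_b'^*e^{it\Li}\xi\|+\|r_b'^*e^{it\Li}\xi\|\le Ce^{2R-\gamma|t|/2}.
\end{equation}

Put $\Gamma_b(t)=\eta_b(U(-t))U(t)=\ell_b'^*U(-t)\ell_b'U(t)$. A \emph{chain of size $R$} is a product of at most $R$ operators on $\F$ of the following types, all referring to the ball of radius $R$.
\begin{enumerate}
\item Left multiplication by $e^{itH'}$, $|t|\le R$, where $H'$ is $H$ with some bonds in the ball deleted. The sum of these times $t$ is the \emph{duration} of the chain.
\item Right multiplication by $\Gamma_b(t)$, with $|t|\le R$ and $b$ in the ball.
\item An operator which kills the words meeting a set $\Lambda$ in the ball and otherwise acts only on the faces of $\Lambda$, with norm at most $e^R$ even after shifts $|y_f|\le\gamma$ of its output variables.
\end{enumerate}
The translate of $\varphi$ by $x$ is denoted by $\varphi^x$.

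\begin{lemma}\label{l:loc}
\textup{(i)} If $\psi$ is tame and $\|\psi\|\le\varepsilon\le1$, then $\varepsilon^{-9/10}\psi$ is tame.

\textup{(ii)} If $\varphi,\psi$ are tame and $\tau(\varphi)=0$, then $\sum_x|\langle\varphi^x,\psi\rangle|\le C$.

\textup{(iii)} Let $\psi$ have size $R\ge2$. Let $K$ be a chain of size $R$ and duration zero, or let $K=e^{it\Li}$ with $|t|\le R$. Then for every $R'\ge R$ the vector $K\psi$ is within $e^{-R'}$ of a vector of size $R'^C$.
\end{lemma}

We use the Lieb--Robinson bound in the following form.

\begin{proposition}[\cite{NRSS}]\label{p:LR}
Let $Q$ be bounded and commute with all terms of $H$ that do not meet a set $X$. Let $H'$ be a sum of terms of $H$, and let $H''$ be obtained from $H'$ by deleting terms at distance at least $l$ from $X$. Then
\[
\|e^{itH'}Qe^{-itH'}-e^{itH''}Qe^{-itH''}\|\le C|X|\,\|Q\|\,e^{C|t|-l}.
\]
\end{proposition}

Its proof allows unbounded on-site terms and uses only that terms on disjoint sets commute.

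\begin{proof}[Proof of Lemma \ref{l:loc}]
(i) For $R\le\varepsilon^{-1/(10m)}$ approximate by zero. For larger $R$ we have $\varepsilon^{-9/10}\le R^{9m}$, and we use the tameness of $\psi$ with exponent $10m$.

(ii) Write $\varphi$ and $\psi$ as sums of \emph{dyadic pieces}, the differences of successive approximations, of sizes $C2^j$ and norms $C_m2^{-jm}$. The pieces of $\varphi$ may be taken traceless. Two pieces of size at most $R$ have disjoint supports, and so are orthogonal, for all but $CR^d$ values of $x$.

(iii) Let $B$ be the ball of radius $2R$ and $W(t)=e^{itH^B}$. This unitary commutes with the factors of types (2) and (3). As the duration is zero, the chain does not change if each factor of type (1) is replaced by $W(-T-t)e^{itH'}W(T)$, where $T$ is the sum of the preceding times, $|T|\le R^2$. The generator of this unitary consists of $S_B$ and of bonds meeting $B$, evolved by $H^B$. By Proposition \ref{p:LR} and Duhamel's formula, deleting all terms outside the ball of radius $R'^C$ changes the unitary by less than $e^{-R'^4}$. Factors of type (2) are localized by Proposition \ref{p:LR} with $Q=\ell_b'$.

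Now expand all unitaries in Dyson series in $v$, and truncate at an order which is a large power of $R'$. What remains is a superposition of products of $e^{ish_x}$, creation and annihilation operators, and factors of type (3). There are at most $R'^C$ factors, and each increases \eqref{size} by at most $\exp(R'^C)$. This proves the claim for chains. For $K=e^{it\Li}$ we have $K\psi=Y\psi Y^*$ with $Y=U(t)W(-t)$, and $Y$ is treated in the same way.
\end{proof}

\section{Equilibrium Properties}\label{s:eq}

For a bond $b$ put
\begin{equation}\label{Db}
\Gamma_b=\int_{\mathbb R}\Gamma_b(s)\,ds,\qquad
\D_bq=q\,\Gamma_b-\int_{\mathbb R}U(-s)\,\eta_b\bigl(U(s)q\bigr)\,ds .
\end{equation}
If $v=0$ and $q$ is a function of the $h_x$, then $\D_bq$ is $q$ minus its microcanonical average over the bond $b$. We call $q$ \emph{odd} if it changes sign under a lattice inversion $x\mapsto y-x$ with $|y|\le2$. An odd observable has zero mean in every state that is a function of $H$. The next theorem says that it is then a sum of local terms \eqref{Db}, exactly and at fixed $v$.

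\begin{theorem}\label{t:dec}
Let $q$ be odd and strongly tame, with $\|q\|_{L^3}\le C$ and $\|q\|_{(0)}\le\varepsilon\le C$. Then there is a tame family $(q_b)$ such that
\[
q=\varepsilon^{4/5}\sum_b\D_bq_b .
\]
\end{theorem}

We need some notation and three lemmas. A \emph{cell} $A$ is a site or a bond, and $\rho_A$ is $\rho$ or $\rho_2$ accordingly. For $b=\{x,y\}$ let $\|\psi\|_{(b)}$ be the infimum of $\|\psi'\|_{(x)}+\|\psi''\|_{(y)}$ over $\psi=\psi'+\psi''$. A \emph{source} on $A$ is an $\F$-valued measure $Z$ on $\mathbb R$ with finite norm $\int\|Z(ds)\|_{(A)}$. It represents the vector
\[
[Z]=\int U(-s)\,Z(ds).
\]
In convolution notation, $U(t)[Z]=(U*Z)(t)$.

A convolution operator on sources is \emph{tame} if, for all $m$ and $R$, it is within $C_mR^{-m}$ in norm of an operator whose kernel at $s$ is a superposition of chains of size $R$ and duration $s$, supported in $|s|\le R$ and of total mass at most $e^R$. The balls are centered at the input cell. Sums and products of tame operators are tame. So is $(1+T)^{-1}$ if $T$ is tame and $\|T\|\le\frac12$, as one sees by truncating the Neumann series after $R$ terms.

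Given a bond $b$, list the sites $y_1,y_2,\dots$ by increasing distance from $b$, and put $\Lambda_N=\{y_1,\dots,y_N\}$. These sets are connected, $\Lambda_2=b$, and $\Lambda_N$ contains a ball of radius $cN^{1/d}-C$ around $b$. Put $\mu_{y_j}(E)=c_je^{-E^2/j^2}$, normalized by $\int\mu_{y_j}\rho=1$, and let $\mu_Y=\prod_{y\in Y}\mu_y(h_y)$. Since $\int\mu_{y_j}^2\rho=1+O(j^{-2})$, we have for $Y\subset\Lambda_N$
\begin{equation}\label{mu}
\|S_Y^j\mu_Y\Omega\|\le C_jN^{2j},\qquad j\ge0 .
\end{equation}
We also have
\begin{equation}\label{sub}
\rho_N(S)\le CN^{p+1}\rho(S),
\end{equation}
because one of the $N$ summands of $S$ has modulus at least $|S|/N$. This bound will let us put the energy of $N$ sites on one site at polynomial cost. It is the reason for \eqref{rho}.

Fix $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta=1$. For a function $\beta(t)$ with values in $P_A\F$ put
\[
(\E_A\beta)(s)=\frac1{2\pi\rho_A(S_A)}\int\vartheta(t)\,U_A^0(-t)\,\beta(s+t)\,dt .
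\]
Under $P_A$ the variable $S_A$ is integrated with the density $\rho_A$. So Fourier inversion gives $P_AU_A^0(u-s)(\E_A\beta)(s)=\vartheta(u-s)\beta(u)$, and hence
\begin{equation}\label{inv}
P_AU_A^0*\E_A\beta=\beta .
\end{equation}
This holds whenever $\beta$ is continuous and $\E_A\beta$ is a source. For a cell $A\subset\Lambda=\Lambda_N$ and $X\in\M$ define
\[
K^X_{\Lambda,A}Z=\E_A\bigl(\mu_{\Lambda\setminus A}P_\Lambda X\,U*Z\bigr),\qquad
\N_AZ=\E_A\bigl(P_A(U-U_A^0)*Z\bigr).
\]
Let $|X|$ be the maximum of $\|(\operatorname{ad}_H^jX)^\theta\|$ over $j\le p+5$ and over the shifts $\theta\in\{0,\pm i\gamma\}$ at the sites of $b$.

\begin{lemma}\label{l:K}
For $x\in b$ and $z\in A$, the convolution kernel $K(s)$ of $K^X_{\Lambda,A}$ satisfies
\begin{align}
\|K(s)\psi\|_{(z)}&\le CN^C\,|X|\,e^{-\gamma|s|/2}\|\psi\|_{(x)},\label{K1}\\
\|K(s)\psi\|_{(z)}&\le CN^C(\|X\|\,|X|)^{1/2}\|\psi\|.\label{K2}
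\end{align}
The operator $\N_A$ has norm at most $Cv$ on sources on $A$. It is tame, and $K^1_{\Lambda,A}$ is tame with constants $C_mN^{C_m}$.
\end{lemma}

\begin{proof}
Put $Y_1(t)=U_A^0(-t)U_\Lambda^0(t)$ and $Y_2(t)=U_\Lambda^0(-t)U(t)$. Their generators consist of $O(N)$ bonds, so their $j$-th derivatives are bounded by $C_jN^j$. Since $H^\Lambda$ commutes with $\mu_{\Lambda\setminus A}P_\Lambda$,
\begin{gather*}
K(s)=\frac1{2\pi}\int\vartheta(t)\,Y_1(t)\,Q(t)\,Y_2(t)\,X(-t)\,dt\;U(s),\\
Q(t)=\rho_A(S_A)^{-1}e^{-itS_\Lambda}\mu_{\Lambda\setminus A}P_\Lambda e^{itS_\Lambda}.
\end{gather*}
The operator $Q(t)$ kills the words meeting $\Lambda$. On other words it acts on the faces of $\Lambda$ with an explicit kernel.

For integers $\alpha,\alpha'$ let $1_\alpha$ and $1'_{\alpha'}$ be the projections on $S^r_\Lambda\in[\alpha,\alpha+1)$ and $S_A^r\in[\alpha',\alpha'+1)$. They are right operators, so they commute with all the factors other than $Q(t)$. By \eqref{mu} and \eqref{sub}, the Hilbert--Schmidt norm of the kernel of $1'_{\alpha'}Q(t)1_\alpha$ is at most
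\[
CN^C\bigl(\rho(\alpha)/\rho(\alpha')\bigr)^{1/2}\le CN^C\langle\alpha-\alpha'\rangle^{p/2}.
\]
After multiplication of this kernel by $e^{it(\alpha'-\alpha)}$, its $j$-th derivative in $t$ obeys the same bound with $C_jN^{C_j}$ in place of $CN^C$.

The output shift $\Sigma^z_{\pm i\gamma}$ commutes with $Y_1$ and changes the kernel of $Q$ by a bounded factor. An input shift $\Sigma^x_{-\theta}$, $\theta\in\{0,\pm i\gamma\}$, can be moved to the left until it meets $Q$. It replaces $H,X$ by $H^\theta,X^\theta$, and also changes the kernel of $Q$ by a bounded factor. Integrating by parts $m$ times in $t$, we obtain
\begin{equation}\label{block}
\|1'_{\alpha'}\Sigma^z_{\pm i\gamma}K(s)\Sigma^x_{-\theta}1_\alpha\|\le C_mN^{C_m}|X|\,\langle\alpha-\alpha'\rangle^{p/2-m}\,\|e^{isH^\theta}\| .
\end{equation}
This holds for $m\le p+5$, and for all $m$ if $X=1$. For $m=0$ and $\theta=0$ we may replace $|X|$ by $\|X\|$. Schur's test with $\theta=i\gamma\operatorname{sign}s$ and \eqref{shift} give \eqref{K1}. The geometric mean of the cases $m=0$ and $m=\lfloor p+5\rfloor$ with $\theta=0$ gives \eqref{K2}.

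For $\N_A$ take $\Lambda=A$ and replace $Y_2(t)X(-t)U(s)$ by $U_A^0(s)(Y_2(s+t)-1)$. After the shift, the first factor has norm $e^{-\gamma|s|}$. The second factor and its derivatives are $O(v\langle s\rangle e^{Cv|s|})$. So $\|\N_A\|\le Cv$.

To prove tameness, restrict $s$ to $|s|\le R$ and multiply the kernel of $Q$ by $f_R(S_A'-S_\Lambda)$. Here $S_A'$ and $S_\Lambda$ are the output and input energies, and $f_R(u)=\pi^{-1/2}\int_{-R}^Re^{-(u-u')^2}du'$. Since $|1-f_R(u)|\le Ce^{-(R-|\Re u|)_+^2}$ in the strip, the proof of \eqref{block} shows that the error is $C_mN^{C_m}R^{-m}$. The new kernel is an integral of chains $U_A^0(-t)\,\mathcal C\,U(s+t)$, where $\mathcal C$ is $Q(0)$ multiplied by $f_R$ and is of type (3). For $\N_A$ there are also chains ending in $U_A^0(s+t)$.
\end{proof}

For a site $z\in\Lambda=\Lambda_N$ define $\Pi_{N,z}=(1+\N_z)^{-1}K^1_{\Lambda,z}$. By \eqref{inv}, $P_zU*Y=P_zU_z^0*(1+\N_z)Y$ for every source $Y$ on $z$. Using \eqref{inv} again, we get the exact relation
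\begin{equation}\label{Pi}
P_zU(t)\,[\Pi_{N,z}Z]=\mu_{\Lambda\setminus z}\,P_\Lambda U(t)\,[Z]\qquad\text{for all }t .
\end{equation}
Note that $\Pi_{N,z}Z$ depends on $Z$ only through the function $P_\Lambda U(t)[Z]$.

On sources, \eqref{Db} becomes $\D_bZ=Z\Gamma_b-\eta_bU*Z$, so that $[\D_bZ]=\D_b[Z]$. Put
\[
I_b=\{q\in\F:\ P_bU(t)q=0\ \text{for all }t\}.
\]

\begin{lemma}\label{l:D}
The operator $\D_b$ on sources on $b$ is tame. There is a tame operator $\mathcal R_b$ of norm at most $Cv$ such that
\begin{equation}\label{R}
\D_b[Z]=[Z]+[\mathcal R_bZ]\qquad\text{whenever }[Z]\in I_b .
\end{equation}
Moreover, for all $N\ge2$ and $z\in\Lambda_N$,
\begin{equation}\label{PiD}
\|\Pi_{N,z}\D_b\|\le Cv^{1/8}e^{-cN^{1/d}} .
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $b$. Apply the left shift to the factor $U(-s)$ in $\Gamma(s)=\ell'^*U(-s)\ell'U(s)$. This gives $\|\Gamma(s)\|\le Ce^{-\gamma|s|/2}$. The bound survives conjugation by $\Sigma^x_{\pm i\gamma}$, since the scalars $\theta$ in $U(-s)$ and $U(s)$ cancel. Replacing $U$ by $U_b^0$ changes $\Gamma(s)$ by $O(ve^{-c|s|})$ in the same norms, by Duhamel's formula. After this replacement $\Gamma$ becomes
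\begin{equation}\label{gold}
\int ds\int\sigma^2(S',S_b)\rho_2(S')\,e^{is(S_b-S')}\,dS'=2\pi g(0)^2=1 .
\end{equation}
By mirror symmetry, $\|\psi(\Gamma-1)\|_{(x)}\le Cv\|\psi\|_{(x)}$ for $x\in b$. Similarly, by Lemma \ref{l:shift}, the operators $\eta U(s)$ and $\eta U_b^0(s)$ are $O(e^{-c|s|})$ in the norm $\|\cdot\|_{(x)}$, and their difference is $O(ve^{-c|s|})$. Truncation in $s$ shows that all these operators are tame.

Let $[Z]\in I_b$. By \eqref{inv}, $P_bU_b^0*(Z+\N_bZ)=P_bU*Z=0$. So $\phi=\int U_b^0(-s)(Z+\N_bZ)(ds)$ satisfies $P_be^{itS_b}\phi=0$ for all $t$. Hence $P_bf(S_b)\phi=0$ for all bounded $f$, and $\eta U_b^0(t)\phi=0$ by \eqref{eta}. This proves \eqref{R} with
\[
\mathcal RZ=Z(\Gamma-1)-\eta(U-U_b^0)*Z+\eta U_b^0*\N_bZ .
\]

It remains to prove \eqref{PiD}. Let $\Lambda=\Lambda_N$, $\beta\in\M^\Lambda$ and $q=[Z]$. By the symmetry of $\eta$,
\[
\int\tau\bigl(\beta U(t-s)\,\eta(U(s)q)\bigr)ds=\int\tau\bigl(\beta\,\eta(U(t-s))\,U(s)q\bigr)ds=\tau\bigl(\beta\,\Gamma U(t)q\bigr).
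\]
Thus $P_\Lambda U(t)\D q=P_\Lambda[U(t)q,\Gamma]$. Let $\Gamma_\Lambda$ be defined like $\Gamma$, with $H_\Lambda$ in place of $H$. It commutes with $\M^\Lambda$, so it can be subtracted from $\Gamma$ in the last commutator. With $X=\Gamma-\Gamma_\Lambda$ we obtain
\begin{equation}\label{tail}
K^1_{\Lambda,z}\D Z=K^1_{\Lambda,z}(ZX)-K^X_{\Lambda,z}Z .
\end{equation}
The estimates on $\Gamma$ hold for $\Gamma_\Lambda$ too. So $\|X\|\le Cv$ and $\|\psi X\|_{(x)}\le C\|\psi\|_{(x)}$. Proposition \ref{p:LR} with $Q=\ell'$, together with the decay in $s$, gives $\|X\|\le Ce^{-cN^{1/d}}$.

We also have $|X|\le CN^C$. Indeed, $H_\Lambda+H^\Lambda$ commutes with $e^{isH_\Lambda}$. So $\operatorname{ad}_H^je^{isH_\Lambda}$ is a sum of terms $Ye^{isH_\Lambda}Y'$, where $Y,Y'$ are products of iterated commutators of the bonds leaving $\Lambda$. These and the commutators of $\ell'$ stay bounded under shifts, so the left shift again gives exponential decay in $s$.

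Applying the geometric mean of \eqref{K1} and \eqref{K2} to both terms of \eqref{tail} gives the bound $CN^C\|X\|^{1/4}$. This implies \eqref{PiD}.
\end{proof}

\begin{lemma}\label{l:odd}
Let $q$ be as in Theorem \ref{t:dec}, let $b\ni0$, and let $Z_q$ be the point mass $q$ at $s=0$. Then for all $m$
\[
\|\Pi_{N,z}Z_q\|\le\min(C\varepsilon N^C,\ C_mN^{-m}).
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{K1}. For the second we may assume that $N$ is large. We first show that, with $\Lambda=\Lambda_N$,
\begin{equation}\label{clus}
\sup_t\|P_\Lambda U(t)q\|\le C_mN^{-m}.
\end{equation}
Put $l=N^{1/(4d)}$. By tameness we may assume that $q$ is odd and supported in a symmetric set $Y$ of diameter $O(l^{1/(2d)})$.

Let $|t|\ge N^{-1/4}$. Shift all sites of $\Lambda\setminus Y$ by $\theta=ic\min(|t|,1)\operatorname{sign}t$. Since $\log\rho$ is real on $\mathbb R$, we have $|\rho(E+\theta)|\le\rho(E)e^{C|\theta|^2}$. So \eqref{shift} gives
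\[
\|P_\Lambda U(t)q\|\le C\exp\bigl(CN|\theta|^2-N|\theta t|/4\bigr)\le Ce^{-c\sqrt N}.
\]

Let $|t|\le N^{-1/4}$. We use a cluster argument with two copies of the system, as in \cite{KGKRE}. Take a box $B\subset\Lambda$ of side about $l$, symmetric under the inversion, and put $U_B=e^{itH_B}$. Then $\tau(U_Bq)=0$ by symmetry, and $|\tau(U_B)-1|\le Ct^2l^d\le\frac12$. Therefore
\[
\tau(U_B)\,P_\Lambda U(t)q=(P_\Lambda\otimes\tau)\bigl((U(t)\otimes U_B)(q\otimes1-1\otimes q)\bigr).
\]
Expand $U(t)\otimes U_B$ in $v$. Group the terms according to the set $\mathcal C$ of occurring bonds that are connected to $Y$ through occurring bonds. The terms with a given $\mathcal C$ sum to a product of two operators. The first lives on the sites of $Y\cup\mathcal C$ and has norm at most $(e^{Cv|t|}-1)^{|\mathcal C|}$. The second is a unitary on the other sites.

If $\mathcal C$ lies in $B$, the first operator is symmetric under the exchange of the copies, and its sites are traced out in both copies. So the contribution vanishes. Otherwise $|\mathcal C|\ge cl$. There are at most $C^{|Y|+j}$ sets $\mathcal C$ with $j$ bonds, so the total is at most $C^{|Y|}\sum_{j\ge cl}(CN^{-1/4})^j\le e^{-cl}$. This proves \eqref{clus}.

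Now split $K(s)q$, with $X=1$, according to the output energy. By the definition of $\E_z$, the part with $|\alpha'|\le E_*$ is at most $CE_*^{p/2}$ times the left side of \eqref{clus}. By \eqref{block} with $\theta=0$, the rest is at most
\[
CN^C\bigl(\|q\,1(|S_\Lambda|>E_*/2)\|+E_*^{-1}\bigr)\le CN^CE_*^{-1/3}.
\]
Here we used H\"older's and Chebyshev's inequalities and $\|q\|_{L^3}\le C$. Taking for $E_*$ a large power of $N$, we get $\|K(s)q\|_{(z)}\le C_mN^{-m}$ for all $m$. The geometric mean with \eqref{K1} is integrable in $s$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dec}]
Fix a bond $b$. By \eqref{Pi} and $\int\mu_y\rho=1$, for every source $Z$ on $b$ we have
\begin{align*}
[Z]-[\Pi_{2,y_1}Z]&\in I_b,\\
[\Pi_{N,z}Z]-[\Pi_{N,z'}Z]&\in I_{\{z,z'\}}&&\text{if $z,z'\in\Lambda_N$ are adjacent},\\
[\Pi_{N,z}Z]-[\Pi_{N+1,z}Z]&\in I_{\{z,y_{N+1}\}}&&\text{if $z\in\Lambda_N$ is adjacent to $y_{N+1}$}.
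\end{align*}
For instance, in the second line $P_{\{z,z'\}}U(t)$ maps both terms to the same vector $\mu_{\Lambda_N\setminus\{z,z'\}}P_{\Lambda_N}U(t)[Z]$. The other lines are checked in the same way.

Choose a sequence of pairs $(N,z)$ which starts at $(2,y_1)$, ends with $N=L^d$, proceeds by the steps in the second and third lines, and contains each $N$ at most $N$ times. This is possible because $\Lambda_N$ is connected. Assign the difference of sources in each line to the bond indicated. We obtain a family $\Delta_bZ$ of sources indexed by bonds, whose member on $b'$ represents an element of $I_{b'}$. If $\tau(U(t)[Z])=0$ for all $t$, the last term $\Pi_{L^d,z}Z$ vanishes, and the members represent vectors with sum $[Z]$.

Define a second family $T_bZ$ like $\Delta_b\mathcal R_bZ$, but with each $\Pi_{N,z}\mathcal R_bZ$ replaced by $\Pi_{N,z}\D_bZ$. If $[Z]\in I_b$, these two families coincide, by \eqref{R} and $b\subset\Lambda_N$. Also $\tau(U(t)\D_b[Z])=\tau([U(t)[Z],\Gamma_b])=0$. So in this case the members of $T_bZ$ lie in the respective spaces $I_{b'}$ and add up to $\D_b[Z]-[Z]$.

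The maps $T_b$ define an operator $T$ on families of sources, normed by the sum of the norms. By Lemma \ref{l:D}, $\|T\|\le Cv^{1/8}\le\frac12$. It is tame: by \eqref{PiD} the terms with $N>R^\delta$ can be discarded, and for $\delta=\delta(m)$ small the constants $N^{C_m}$ of the others are harmless.

Now take $b\ni0$, and put $Z^0=\Delta_bZ_q$ and $Z=(1+T)^{-1}Z^0$. Since $q$ is odd, $\tau(U(t)q)=0$. Every term of the Neumann series has its members in the spaces $I_{b'}$. Hence
\[
\sum_{b'}\D_{b'}[Z_{b'}]=\sum_{b'}[((1+T)Z)_{b'}]=\sum_{b'}[Z^0_{b'}]=q .
\]
By Lemma \ref{l:odd}, $\|Z\|\le2\|Z^0\|\le C\varepsilon^{9/10}$.

The family $([Z_{b'}])$ is tame. Indeed, by Lemma \ref{l:odd} we may discard the terms $N>R^\delta$ of $Z^0$, and then replace all operators by their approximations of size $R$. The error is $C_mR^{-m}$. After the factor $U(-s)$ in $[\,\cdot\,]$ is included, we are left with a superposition of chains of size $R^C$ and duration zero applied to $q$. Its mass and norm are at most $\exp(R^C)$. As $q$ is strongly tame, we may replace it by a vector whose size is a power of $R$, and Lemma \ref{l:loc}(iii) applies. By Lemma \ref{l:loc}(i), the family $q_{b'}=\varepsilon^{-4/5}[Z_{b'}]$ is tame too.
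\end{proof}

\section{Time Evolution}\label{s:time}

Let $\partial_b:\F\to\F_b'$ mark one letter $b$ of a word, in all possible ways. Then $\partial_b^*\partial_b$ counts the letters $b$. Put $\delta_b=\ell_b'-r_b'$. For a family $\xi=(\xi_b)$ with $\xi_b\in\F_b'$ define
\begin{equation}\label{M}
w(s)=\sum_be^{-is\Li}\delta_b^*e^{is\Li}\xi_b,\qquad
M^\pm(\xi)=\sum_b\partial_b^*\xi_b-iv\int_0^{\pm\infty}w(s)\,ds .
\end{equation}
The vectors $M^+$ and $M^-$ play the part of forward and backward martingale increments. Their correlations decay rapidly in one direction of time, although energy is conserved.

\begin{theorem}\label{t:mart}
If $\xi$ is tame, then $M^\pm(\xi)$ are tame and traceless. For every tame $\varphi$ with $\tau(\varphi)=0$ and every $m$,
\begin{equation}\label{mart}
\sum_x|\langle\varphi^x,e^{it\Li}M^\pm(\xi)\rangle|\le C_m\langle t\rangle^{-m},\qquad\pm t\ge0 .
\end{equation}
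If $\xi_b=r_b'q_b$ with $(q_b)$ tame, then
\begin{equation}\label{diff}
M^+(\xi)-M^-(\xi)=iv\sum_b\D_bq_b .
\end{equation}
\end{theorem}

\begin{proof}
Approximate $\xi$ by a family of size $c|s|$ and use \eqref{decay}. This gives $\|w(s)\|\le C_m\langle s\rangle^{-m}$. It follows that the vectors $\langle s\rangle^me^{it\Li}w(s)$, $|t|\le|s|$, are tame uniformly in $s$ and $t$. Indeed, for $R\le\langle s\rangle^C$ we approximate by zero, and for larger $R$ we use Lemma \ref{l:loc}(iii). On words with at most $R$ letters $\|\partial_b\|\le\sqrt R$, so a decomposition into dyadic pieces shows that $\sum\partial_b^*\xi_b$ is tame. Thus $M^\pm$ are tame. They are traceless because $\partial_b\Omega=\delta_b\Omega=0$.

From the definitions, $\partial_bV_b=V_b\partial_b+\ell_b'$ and $\partial_bV_b^r=V_b^r\partial_b+r_b'$, while $\partial_b$ commutes with the other terms of $\Li$. So $\partial_b\Li=\Li\partial_b+v\delta_b$. As $\delta_b$ is bounded, we may integrate this relation. Taking adjoints,
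\[
\sum_b\partial_b^*e^{it\Li}\xi_b=e^{it\Li}\Bigl(\sum_b\partial_b^*\xi_b-iv\int_0^tw(s)\,ds\Bigr).
\]
Consequently
\begin{equation}\label{key}
\langle\varphi^x,e^{it\Li}M^\pm\rangle=\sum_b\langle\partial_b\varphi^x,e^{it\Li}\xi_b\rangle-iv\int_t^{\pm\infty}\langle\varphi^x,e^{it\Li}w(s)\rangle\,ds .
\end{equation}
For $\pm t\ge0$ the integral involves only $|s|\ge|t|$. By Lemma \ref{l:loc}(ii), the sum over $x$ of the moduli of the last term is at most $C_mv\langle t\rangle^{-m}$.

In the first term, split $\varphi$ and $\xi$ into dyadic pieces. Consider two pieces, and let $R$ be the larger of their sizes. At most $CR^C$ pairs $(x,b)$ contribute, since $\partial_b$ kills a vector whose support does not contain $b$. By unitarity and \eqref{decay}, each contribution is at most
\[
\min\bigl(C_mR^{-m},\ Ce^{CR-\gamma|t|/2}\bigr).
\]
Summing over the pieces gives \eqref{mart}.

Finally, write $V_b'=\ell_b'+\ell_b'^*$. For $\xi_b=AV_b'B$ we have $\delta_b^*\xi_b=\eta_b(A)B-A\eta_b(B)$, so the term $b$ of $w(s)$ equals
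\begin{equation}\label{w}
U(-s)\,\eta_b(U(s)A)\,B-A\,\eta_b(BU(-s))\,U(s).
\end{equation}
With $A=q_b$ and $B=1$, the integral of \eqref{w} over $\mathbb R$ is $-\D_bq_b$. This proves \eqref{diff}.
\end{proof}

\section{Diffusion at Fixed Coupling}

\begin{theorem}\label{t:main}
There are $v_0>0$ and $C$, depending only on $d,\rho,g$, such that the following holds for $0<v\le v_0$ and all $L\ge5$, with $D=v^2/2$.

\textup{(i)} For all $t\ge1$,
\[
|\kappa_L(t)-\chi D|\le CD(\sqrt v+1/t).
\]

\textup{(ii)} For all $k\ne0$ and $\Re z>0$,
\[
\Bigl|\,(z+D\lambda(k))\int_0^\infty e^{-zt}C_L(k,t)\,dt-\chi\Bigr|\le C\sqrt v .
\]

\textup{(iii)} For all $k$ and $t\ge0$,
\[
|C_L(k,t)-\chi e^{-D\lambda(k)t}|\le C\sqrt v .
\]
For $k\neq0$ we also have $\int_0^\infty|C_L(k,t)|^2dt\le C/(D\lambda(k))$.
\end{theorem}

The theorem follows from a microscopic form of Fourier's law. Since $j_{0y}$ has no component on the empty word, we can write $j_{0y}=v\sum_b\partial_b^*\xi^y_b$. Here $\xi_b^y$ is obtained from $v^{-1}j_{0y}$ by dividing each word by its length and applying $\partial_b$. The family $\xi^y$ has bounded size and is affine in $v$. At $v=0$ it vanishes for $|y|=2$. For $|y|=1$ it then has the single member
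\begin{equation}\label{xi0}
-\tfrac i2\,\delta_b\phi,\qquad b=\{0,y\},\quad\phi=h_0-h_y .
\end{equation}

\begin{lemma}\label{l:cur}
For $1\le|y|\le2$ there are tame families $\zeta^y$ such that
\[
j_{0y}=D(e_0-e_y)\,1_{|y|=1}+vM^+(\xi^y)+v^{9/5}\bigl(M^+(\zeta^y)-M^-(\zeta^y)\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{M}, $j_{0y}=D(e_0-e_y)1_{|y|=1}+vM^+(\xi^y)+v^2q$, where
\[
q=i\int_0^\infty w(s)\,ds-\tfrac12(e_0-e_y)\,1_{|y|=1}.
\]
Let $\Li_0$ be $\Li$ at $v=0$. The vector $\delta_b^*e^{is\Li_0}\delta_b\phi$ is the function of the energies
\[
2\int\sigma^2(S',S)\cos\bigl(s(S'-S)\bigr)\bigl(\phi(E)-\phi(E')\bigr)\rho(E_0')\rho(E_y')\,dE' .
\]
The term $\phi(E')$ drops out by antisymmetry. So, as in \eqref{gold},
\begin{equation}\label{FGR}
\int_0^\infty\delta_b^*e^{is\Li_0}\delta_b\phi\;ds=\phi .
\end{equation}
By \eqref{xi0}, this means that $q=0$ at $v=0$.

We check the hypotheses of Theorem \ref{t:dec}. The vector $q$ is odd under $x\mapsto y-x$, because $j_{0y}$ is odd and the construction is covariant. The shift $\Sigma^0_{\pm i\gamma}$ changes $\Li$ by $O(v)$. Combining it with the left and right shifts, as in \eqref{decay}, we get $\|w(s)\|_{(0)}\le Ce^{-c|s|}$. With Lemma \ref{l:loc}(iii) this shows that $q$ is strongly tame.

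The free evolution does not enlarge supports. So only boundedly many bonds enter Duhamel's formula for $e^{is\Li}-e^{is\Li_0}$ on a local vector. Therefore $w(s)$ differs from its value at $v=0$ by $O(ve^{-c|s|})$ in the norm $\|\cdot\|_{(0)}$, and $\|q\|_{(0)}\le Cv$.

Each $\xi_b^y$ is a finite sum of terms $AV_b'B$ in which one of $A,B$ is bounded and the other is in $L^4$. By \eqref{w}, $\|w(s)\|_{L^4}\le C$. Interpolation with the decay in $L^2$ gives $\|q\|_{L^3}\le C$. Theorem \ref{t:dec} with $\varepsilon=Cv$ and \eqref{diff} now prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(i) The gradient terms cancel in $J$. So Lemma \ref{l:cur} gives
\[
J=v\widehat M+v^{9/5}(\widehat M^+-\widehat M^-).
\]
Each vector on the right is $L^{-d/2}$ times the sum of the translates of a vector \eqref{M} with tame $\xi$. For $\widehat M$ this vector is $M^+(\xi)$ with $\xi=\sum_{y_1>0}y_1\xi^y$. By \eqref{mart}, the three autocorrelation functions decay rapidly. In particular $\|\int_0^te^{is\Li}\widehat M^\pm ds\|^2\le Ct$.

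Let $F(s)=\langle\widehat M,e^{is\Li}\widehat M\rangle$, $s\ge0$. We have $M^+(\xi)=\sum\partial_b^*\xi_b+v\psi$ with $\psi$ tame and traceless. By \eqref{mart} and \eqref{key}, $F(s)$ equals $\sum_{x,b}\langle\partial_b\varphi^x,e^{is\Li}\xi_b\rangle+O(v\langle s\rangle^{-3})$ with $\varphi=\sum\partial_b^*\xi_b$. This sum has boundedly many terms. Duhamel's formula after a left shift lets us set $v=0$ in it, with an error $O(ve^{-cs})$. By \eqref{xi0},
\[
F(s)=\tfrac14\langle\phi,\delta_b^*e^{is\Li_0}\delta_b\phi\rangle+O(v\langle s\rangle^{-3}).
\]
By \eqref{FGR} and $\|\phi\|^2=2\chi$, we get $\int_0^\infty F=\chi/2+O(v)$. Hence
\[
\Bigl\|\int_0^te^{is\Li}\widehat M\,ds\Bigr\|^2=2\Re\int_0^t(t-s)F(s)\,ds=t\chi+O(vt+1).
\]
Since $\kappa_L(t)=\frac1{2t}\|\int_0^te^{is\Li}J\,ds\|^2$, assertion (i) follows.

(ii) Write $e=\hat e_k$ and $\lambda=\lambda(k)$. By the antisymmetry of $j_{xy}$,
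\[
i\Li e=-\tfrac12L^{-d/2}\sum_{x,y}e^{ikx}(1-e^{iky})\,j_{x,x+y},
\]
and $|1-e^{iky}|\le C\sqrt\lambda$. So Lemma \ref{l:cur} gives
\[
i\Li e=-D\lambda e+v\sqrt\lambda\,\widehat M^++v^{9/5}\sqrt\lambda\,\widehat M^- .
\]
Now $\widehat M^\pm$ denote Fourier sums of vectors $M^\pm(\cdot)$ of tame families. Let $G=(z-i\Li)^{-1}$ and $f(z)=\langle e,Ge\rangle$, the Laplace transform of $C_L(k,t)$. Then
\begin{equation}\label{f}
(z+D\lambda)f-\|e\|^2=v\sqrt\lambda\,\langle e,G\widehat M^+\rangle+v^{9/5}\sqrt\lambda\,\langle e,G\widehat M^-\rangle .
\end{equation}
The operator $G$ involves only positive times and $G^*$ only negative times. So \eqref{mart} bounds $\langle e,G\widehat M^+\rangle$, $\langle e,G^*\widehat M^-\rangle$ and $\langle\widehat M^-,G^*\widehat M^-\rangle$ by a constant. As $G+G^*\ge0$, the Schwarz inequality gives
\[
|\langle e,G\widehat M^-\rangle|\le C+|\langle e,(G+G^*)\widehat M^-\rangle|\le C+C|f|^{1/2}.
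\]
Also $\|e\|^2=\chi+O(v^2)$. Thus \eqref{f} yields
\[
|(z+D\lambda)f-\chi|\le Cv+Cv^{4/5}(D\lambda|f|)^{1/2}.
\]
Since $|z+D\lambda|\ge D\lambda$, this implies first $D\lambda|f|\le C$, and then
\begin{equation}\label{f2}
|(z+D\lambda)f-\chi|\le Cv^{4/5}.
\end{equation}

(iii) For $k=0$ the correlation is constant and equals $\chi+O(v^2)$. Let $k\ne0$. By \eqref{f2}, $f$ is bounded, so the spectral measure of $\Li$ in the vector $e$ has a density. At frequency $\omega$ this density differs from $\chi D\lambda/(\pi(\omega^2+D^2\lambda^2))$ by at most $Cv^{4/5}/|i\omega+D\lambda|$.

On $|\omega|\le D\lambda/v$ the difference has $L^1$ norm at most $Cv^{4/5}\log(1/v)$. Outside this interval the Cauchy density has mass $O(v)$, and the total masses of the two measures differ by $O(v^2)$. So their distance in total variation is at most $C\sqrt v$. This gives the first assertion. The second follows from $|f(z)|\le C/|z+D\lambda|$ by Plancherel's theorem.
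\end{proof}

Since the bounds are uniform in $L$, the infinite volume limit may be taken before $t\to\infty$. Assertion (i) then excludes ballistic, superdiffusive and subdiffusive transport, as well as localization. Assertion (ii) with $z\downarrow0$ is the stationary form of Fourier's law: the linear response of the energy to a steady source of wave vector $k$ is within a factor $1+O(\sqrt v)$ of $1/(D\lambda(k))$, however small $k$ is. Assertion (iii) contains the van Hove limit for the energy correlations, with convergence uniform in the rescaled time and in the volume. Its last part shows that the correlations decay on the diffusive time scale, with no persistent remainder.

The result has limitations. The limit $n\to\infty$ is taken first, as in \cite{LLP}. We treat only linear response at infinite temperature, and \eqref{sub} restricts us to densities of states with power tails. We have also not proved that $\kappa_L(t)$ converges as $L\to\infty$ and then $t\to\infty$. We have proved that all its limit points lie in the interval $\chi D\,[1-C\sqrt v,\,1+C\sqrt v]$.

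\begin{thebibliography}{99}

\bibitem{BHLLO} C. Bernardin, F. Huveneers, J. L. Lebowitz, C. Liverani, S. Olla, \emph{Green--Kubo formula for weakly coupled systems with noise}, Comm. Math. Phys. \textbf{334} (2015); arXiv:1311.7384.

\bibitem{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, in Mathematical Physics 2000, Imperial College Press, 2000.

\bibitem{BK} J. Bricmont, A. Kupiainen, \emph{Diffusion in energy conserving coupled maps}, Comm. Math. Phys. \textbf{321} (2013).

\bibitem{Bu} A. Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. \textbf{319} (2001).

\bibitem{CH} J. T. Chalker, D. Hahn, \emph{Chaotic many-body quantum dynamics, spectral correlations, and energy diffusion}, arXiv:2510.02198.

\bibitem{CC} I. Charlesworth, B. Collins, \emph{Matrix models for $\varepsilon$-free independence}, Arch. Math. \textbf{116} (2021).

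\bibitem{DF} W. De Roeck, J. Fr\"ohlich, \emph{Diffusion of a massive quantum particle coupled to a quasi-free thermal medium}, Comm. Math. Phys. \textbf{303} (2011).

\bibitem{DL} D. Dolgopyat, C. Liverani, \emph{Energy transfer in a fast-slow Hamiltonian system}, Comm. Math. Phys. \textbf{308} (2011); arXiv:1010.3972.

\bibitem{GQS} Y. Gu, X.-L. Qi, D. Stanford, \emph{Local criticality, diffusion and chaos in generalized Sachdev--Ye--Kitaev models}, J. High Energy Phys. (2017), no. 5, 125.

\bibitem{JP} V. Jak\v si\'c, C.-A. Pillet, \emph{On a model for quantum friction II}, Comm. Math. Phys. \textbf{176} (1996).

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986).

\bibitem{KGKRE} M. Kliesch, C. Gogolin, M. J. Kastoryano, A. Riera, J. Eisert, \emph{Locality of temperature}, Phys. Rev. X \textbf{4} (2014), 031019.

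\bibitem{LLP} J. L. Lebowitz, A. Lytova, L. Pastur, \emph{On a random matrix models of quantum relaxation}, arXiv preprint, November 2007.

\bibitem{LP} J. L. Lebowitz, L. Pastur, \emph{A random matrix model of relaxation}, J. Phys. A \textbf{37} (2004).

\bibitem{LZ} T. J. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988).

\bibitem{MMG} M. Michel, G. Mahler, J. Gemmer, \emph{Fourier's law from Schr\"odinger dynamics}, Phys. Rev. Lett. \textbf{95} (2005), 180602.

\bibitem{NRSS} B. Nachtergaele, H. Raz, B. Schlein, R. Sims, \emph{Lieb--Robinson bounds for harmonic and anharmonic lattice systems}, Comm. Math. Phys. \textbf{286} (2009).

\bibitem{PKRI} K. Pollock, J. D. Kroth, J. Riddell, T. Iadecola, \emph{Group word dynamics from local random matrix Hamiltonians and beyond}, arXiv:2510.23716.

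\bibitem{Pr} T. Prosen, \emph{Lower bounds on high-temperature diffusion constants from quadratically extensive almost conserved operators}, Phys. Rev. E \textbf{89} (2014); arXiv:1310.8629.

\bibitem{Sh} D. Shlyakhtenko, \emph{Random Gaussian band matrices and freeness with amalgamation}, Int. Math. Res. Not. (1996), no. 20.

\bibitem{Sr} M. Srednicki, \emph{The approach to thermal equilibrium in quantized chaotic systems}, J. Phys. A \textbf{32} (1999).

\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. \textbf{283}, 1993.

\bibitem{Vo} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory V}, Invent. Math. \textbf{132} (1998).

\end{thebibliography}

\end{document}
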